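\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title[Square-integrable Ricci curvature]{Four-manifolds with square-integrable Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that on a complete Riemannian $4$-manifold with a Sobolev inequality, the $L^2$-norm of the Ricci tensor controls the $L^2$-norm of the full curvature tensor. The estimate is linear, and it requires no equation, no pointwise curvature bound, and no restriction on the topology. It extends the four-dimensional curvature estimate of Cheeger and Naber to the scale-invariant exponent. As a consequence, the Weyl curvature can be dropped from the hypotheses of the ALE theorem of Tian and Viaclovsky and of the finiteness theorem of Chang, Qing and Yang.
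\end{abstract}
\maketitle

\section{Introduction}

On a closed $4$-manifold, the Gauss--Bonnet formula reads
\begin{align}\label{GB}
32\pi^2\chi(M)=\int_M\Big(|W|^2-2|E|^2+\frac16R^2\Big)dV,
\end{align}
where $W$, $E$ and $R$ are the Weyl, traceless Ricci and scalar curvatures. The energy $\int|Rm|^2$ is therefore controlled by $\int |Ric|^2$ together with the Euler characteristic. A bound for the energy, and a noncollapsing condition, are the basic hypotheses in the compactness theory of Einstein metrics \cite{AC}, \cite{BKN}, and in its extension by Tian and Viaclovsky to Bach-flat and other critical metrics \cite{TV1}, \cite{TV2}, \cite{TV3}.

Cheeger and Naber \cite{CN} discovered that the first hypothesis is redundant if the Ricci curvature is pointwise bounded: a $4$-dimensional unit ball with $|Ric|\le3$ and volume at least $v$ has interior energy at most $C(v)$. Jiang and Naber \cite{JN} proved the same in all dimensions. For critical metrics no pointwise Ricci bound is available. The natural quantity is $\int|Ric|^2$, which is scale-invariant and lies at the endpoint where the integral comparison theory of Petersen and Wei \cite{PW} fails. We prove that this quantity suffices.

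As in \cite{TV1}, noncollapsing is expressed by a Sobolev inequality: for some $\mu\ge0$ and all compactly supported Lipschitz functions $w$,
\begin{align}\label{sob}
\|w\|_{L^4}^2\le C_S\int_M\big(|\nabla w|^2+\mu w^2\big)dV.
\end{align}
The main cases are $\mu=0$ with $M$ noncompact, and $\mu=1$ with $M$ closed.

\begin{theorem}\label{main}
Let $(M,g)$ be a complete connected Riemannian $4$-manifold satisfying \eqref{sob}, and set
\[
\mathcal E=1+\int_M|Ric|^2dV+\mu^2Vol(M),
\]
where the last term is omitted if $\mu=0$. There is a constant $C$, depending only on $C_S$, such that
\begin{align}
\int_M|Rm|^2dV\le C\mathcal E,\qquad Vol(B(x,r))\le C\mathcal E\,r^4
\end{align}
for all $x\in M$ and $r>0$.
\end{theorem}

\begin{remark}
The dependence on $C_S$ cannot be removed. This is shown by the Gibbons--Hawking spaces, and in the closed case by Ozuch's positive Einstein metrics with arbitrarily large $b_2$ \cite{Oz}. The $L^2$ bound for $Ric$ cannot be replaced by an $L^p$ bound with $p<2$, as one sees by attaching many small Burns metrics to a fixed manifold. Nor can it be replaced by $Ric>0$, by Perelman's examples \cite{Per}. Euclidean volume growth for noncompact manifolds with a Sobolev inequality and $Ric\in L^{n/2}$ is due to Carron \cite{Car}.
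\end{remark}

The heart of the matter is the following local statement.

\begin{theorem}\label{local}
There are $\epsilon_0>0$ and $C$, depending only on $C_S$, with the following property. If $(M,g)$ is complete, satisfies \eqref{sob}, and
\[
\int_{B(x,r)}|Ric|^2dV\le\epsilon_0,\qquad \mu r^2\le\epsilon_0,
\]
then $\int_{B(x,\epsilon_0r)}|Rm|^2dV\le C$.
\end{theorem}

The conclusion is boundedness rather than smallness, because the ball may contain an Eguchi--Hanson bubble. Our first application removes the Weyl tensor from the hypotheses of the main theorem of \cite{TV1}.

\begin{corollary}\label{ale}
Let $(M,g)$ be a complete, noncompact, scalar-flat and Bach-flat $4$-manifold which satisfies \eqref{sob} with $\mu=0$. If $\int_M|Ric|^2dV<\infty$, then $M$ has finitely many ends, and each is asymptotically locally Euclidean (ALE) of order $2$.
\end{corollary}

In the same way, $\int|Ric|^2$ may replace $\int|Rm|^2$ in the orbifold compactness theorems of \cite{TV2}, \cite{TV3} that assume a Sobolev bound. The second application is conformally invariant. For closed $(M,g)$, let $\mathcal Y(g)$ be the Yamabe constant, and let
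\[
\sigma(g)=\int_M\Big(\frac1{24}R^2-\frac12|E|^2\Big)dV
\]
be the total $\sigma_2$-curvature studied by Chang, Gursky and Yang \cite{CGY}.

\begin{corollary}\label{conf}
If $(M,g)$ is a closed $4$-manifold with $\mathcal Y(g)\ge\mathcal Y_0>0$, then
\[
\int_M|W|^2dV\le C(\mathcal Y_0)\big(1+\max\{0,-\sigma(g)\}\big).
\]
In particular, for $\sigma_0>0$, the conditions $\mathcal Y(g)>0$ and $\sigma(g)\ge\sigma_0$ imply $\int_M|W|^2dV\le C(\sigma_0)$. The simply connected manifolds carrying such metrics fall into finitely many homeomorphism types. The manifolds carrying such metrics that are also Bach-flat fall into finitely many diffeomorphism types.
\end{corollary}

\begin{remark}
The last assertion was proved by Chang, Qing and Yang \cite{CQY} under an additional bound on $\int|W|^2$. We do not prove diffeomorphism finiteness in the absence of an equation. Our constants come from compactness arguments and are not effective.
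\end{remark}

The paper is arranged as follows. In Section~\ref{limits} we construct limits of manifolds whose Ricci curvature tends to zero in $L^2$, using the time change of \cite{St}, \cite{CMT}. We compare volumes across arbitrarily many scales by a version of Colding's monotonicity formula \cite{Col}, whose error term is quadratic in $Ric$. Section~\ref{regularity} treats almost Euclidean balls; it uses the idea of the transformation theorems of \cite{CN}, \cite{CJN}. In Section~\ref{edges} we rule out nonisolated singularities. There a winding number argument takes the place of the slicing theorem of \cite{CN}, which we do not use. Theorem~\ref{local} is proved in Section~\ref{energy} by an induction on density, as in \cite{AC}, \cite{CN}. Section~\ref{growth} passes from small to large Ricci energy, and Section~\ref{applications} contains the proofs of the corollaries.

\section{Limit spaces}\label{limits}

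All manifolds are complete and satisfy \eqref{sob} with the same $C_S$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $C_S$ and on parameters already fixed. We pass to subsequences without mention. Replacing $g$ by $r^{-2}g$ replaces $\mu$ by $\mu r^2$.

We may assume that $M$ is oriented. Indeed \eqref{sob} lifts to a double cover, as one sees by applying it to the square root of the sum of $w^2$ over the fibers.

Write
\[
\theta(x,r)=\frac{Vol(B(x,r))}{\omega_4r^4},\qquad\omega_4=\frac{\pi^2}2 .
\]
The usual iteration of \eqref{sob} gives $\theta(x,r)\ge c$ when $\mu r^2\le1$.

\subsection{A change of metric and measure}

\begin{lemma}\label{gauge}
Suppose that $\mu_i\to0$, and that $U_i\subset M_i$ are precompact open sets of bounded volume with $\int_{U_i}|Ric|^2\to0$. Then there are numbers $N_i\downarrow4$ and smooth functions $f_i\ge0$ on $U_i$ such that $\bar g=e^{2f}g$ and $d\bar m=e^{2f}dV$ have the following properties.
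\begin{itemize}
\item[(i)] The Bakry--\'Emery tensor $Ric_N$ of $(\bar g,\bar m)$ is nonnegative on $U_i$.
\item[(ii)] $\|e^f-1\|_{L^p}+\|\nabla f\|_{L^2}\to0$ for every $p<\infty$.
\item[(iii)] If $\gamma_i\subset U_i$ has bounded length and stays a fixed distance from $M_i\setminus U_i$, then the $\bar g$-distance between its endpoints is at most $L_g(\gamma_i)+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose smooth $V\ge|Ric|$ with $\|V\|_{L^2(U)}\to0$, and then $k\to\infty$ with $k\|V\|_{L^2(U)}\to0$. Define $N$ by $k=2+4/(N-4)$. For large $i$, functions supported in $U$ satisfy \eqref{sob} with $\mu=0$ and constant $2C_S$. Hence
\[
-\Delta w=kV(1+w)
\]
has a solution $w\ge0$ in $H^1_0(U)$. Multiplying by $w^{p-1}$ and using the Sobolev inequality, we find $\|\nabla w\|_{L^2}\to0$ and $\|w\|_{L^p}\to0$ for every $p$.

Put $f=k^{-1}\log(1+w)$. Then (ii) holds, and $\Delta f+k|\nabla f|^2=-V$. The conformal change formulas give
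\[
Ric_N=Ric-(\Delta f)g-k\,df\otimes df\ge0 .
\]

For (iii), consider $\bar g$-balls $\bar B(y,s)$ with $y\in\gamma$ and $s\le s_0$, where $s_0$ is small and fixed. They lie in $U$ because $\bar g\ge g$. Applying the Sobolev inequality to $(s-\bar d(y,\cdot))_+$, and then H\"older's inequality with (ii), gives
\[
s^2\,\bar m(\bar B(y,s/2))^{p/(2p-2)}\le C\,\bar m(\bar B(y,s)).
\]
For large $p$, iteration yields $\bar m(\bar B(y,s))\ge cs^{41/10}$.

The weighted Laplacian is $e^{-2f}\Delta$. It sends $w$ to $-F$, where $F=kV(1+w)e^{-2f}$ satisfies $\int F^{7/4}d\bar m\to0$. By (i) and the Green function estimate,
\[
w(y)\le C\avg_{\bar B(y,s_0)}w+C\int_0^{s_0}s\,\big(\avg_{\bar B(y,s)}F\big)\,ds .
\]
The first term tends to zero. Since $2-\frac47\cdot\frac{31}{10}>0$, the inequality $w(y)\ge1$ forces $\int_{\bar B(y,s)}F^{7/4}d\bar m\ge cs$ for some $s\le s_0$. By Vitali's lemma, $\gamma\cap\{w\ge1\}$ is covered by $\bar g$-balls whose radii have sum $o(1)$. Outside these balls $e^f\le2^{1/k}\to1$ on $\gamma$, and (iii) follows.
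\end{proof}

The pair $(\bar g,\bar m)$ has the same Dirichlet integral as $g$, and so the same harmonic functions.

\subsection{Almost Ricci-flat sequences}

We call a pointed sequence $(M_i,g_i,x_i)$ \emph{almost Ricci-flat} if $\mu_i\to0$ and $\int_{B(x_i,R)}|Ric|^2\to0$ for every $R$. We call it \emph{tame} if moreover, for every $R$ and all large $i$, we have $\theta(y,s)\le2$ for $y\in B(x_i,R)$ and $s\le1/2$. Both properties survive moving the base points a bounded distance, and rescaling by $r_i^{-2}$ with $r_i\le1$.

In a tame sequence, $Vol(B(x_i,R))$ is bounded for each $R$, by counting the points of a net. We may therefore apply Lemma~\ref{gauge} on $B(x_i,R_i)$, with $R_i\to\infty$ slowly. By (ii) and (iii), the distances and measures of $g$ and of $(\bar g,\bar m)$ have the same limits. Thus $(M_i,g_i,dV,x_i)$ converges in the pointed measured Gromov--Hausdorff sense to an $RCD(0,4)$ space $(X,d,m,x)$, which we call a \emph{limit space}. Here we use the stability of the curvature condition \cite{GMS}; like the convergence results below, it needs the curvature bound only on balls of radii tending to infinity.

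We use the following standard facts, which go back to Cheeger and Colding \cite{CC}.
\begin{itemize}
\item The ratio $\theta(x,r)=m(B(x,r))/\omega_4r^4$ is nonincreasing in $r$. We write $\theta(x)$ and $\theta(X)$ for its limits as $r\to0$ and $r\to\infty$.
\item If $\theta(x,\cdot)$ is constant, then $X$ is a metric measure cone with vertex $x$ \cite{DG}. The set of vertices of a cone is a Euclidean factor. A tangent cone of a cone, at a point other than the vertex, splits off a line \cite{Gi}.
\item $X$ splits off a line if it carries a harmonic function with $|\nabla u|=1$ \cite{ABS}.
\item Harmonic functions of bounded energy on $M_i$, normalized at a point, subconverge locally uniformly and locally strongly in $H^1$. Every harmonic function on $X$ is locally such a limit \cite{AH}.
\end{itemize}

Now fix $p$. For large $i$, every ball $B=B(y,s)$ with $s\le1$ and $y$ at bounded distance from $x_i$ has these properties:
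\begin{itemize}
\item[(P1)] the scale-invariant $L^2$ Poincar\'e inequality holds on $B$;
\item[(P2)] there is a cutoff function $\chi$ on $2B$, equal to $1$ on $B$, for which $s|\nabla\chi|+s^2|\Delta\chi|$ has bounded $L^p$-average;
\item[(P3)] harmonic functions on $2B$ satisfy
\[
s^{-1}\osc_Bu+(\avg_B|\nabla u|^p)^{1/p}\le C(\avg_{2B}|\nabla u|^2)^{1/2}.
\]
\end{itemize}
Indeed, if one of them failed along a sequence of balls, we could rescale these to unit size and apply Lemma~\ref{gauge}. The Poincar\'e inequality, the cutoff functions of \cite{MN} and the Cheng--Yau estimate for $(\bar g,\bar m)$ then give a contradiction, by (ii) and (iii). In (P1) the same ball may be used on both sides \cite[Chapter 5]{SC}.

\subsection{Monotonicity}

Let $f>0$ be harmonic and $v=\log f$, so that $\Delta v=-|\nabla v|^2$. Let $T$ be the traceless part of $\nabla^2v-dv\otimes dv$. It equals $-f$ times the traceless Hessian of $1/f$. We have $|T|^2=|\nabla^2v|^2-2\nabla^2v(\nabla v,\nabla v)$, so Bochner's formula becomes
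\begin{align}\label{boch}
\tfrac12\Delta|\nabla v|^2=|T|^2+Ric(\nabla v,\nabla v).
\end{align}
The Einstein tensor $\mathcal G=Ric-\frac12Rg$ is divergence-free, and
\[
\nabla^2v=T+dv\otimes dv-\tfrac12|\nabla v|^2g .
\]
Therefore $\dv(\mathcal G\nabla v)=\langle Ric,T\rangle+Ric(\nabla v,\nabla v)$. Subtracting \eqref{boch},
\begin{align}\label{dividentity}
\dv\big(\mathcal G\nabla v-\tfrac12\nabla|\nabla v|^2\big)=\langle Ric,T\rangle-|T|^2\le\tfrac14|Ric|^2 .
\end{align}
This is a local form of the conformal invariance of $\sigma(g)$.

\begin{lemma}\label{mono}
Consider a tame sequence and scales $r_i,s_i\le1$ with $r_i/s_i\to0$. Let $(X,x)$ and $(X',x')$ be the limits of $(M_i,s_i^{-2}g_i,x_i)$ and $(M_i,r_i^{-2}g_i,x_i)$. Then
\[
\theta(x)\le\theta(X').
\]
Moreover, $\theta\le1$ on every limit space.
\end{lemma}

\begin{proof}
Let $f$ be the Dirichlet Green function of $B(x_i,1)$ with pole $x_i$. By (P1) and the two-sided volume bounds, $f$ is comparable to $d(x_i,\cdot)^{-2}$ on a ball of fixed size \cite{SC}. Fix a smooth compactly supported $\beta\ge0$ with $\int\beta=1$. For large $t$ set
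\begin{align*}
J(t)&=\int\beta(v-t)\,(\nabla^2v-\mathcal G)(\nabla v,\nabla v)\\
&=\frac12\int(\beta-\beta')(v-t)\,|\nabla v|^4-\int\beta(v-t)\,\mathcal G(\nabla v,\nabla v),
\end{align*}
where we have integrated by parts.

For $t_1<t_2$, multiply \eqref{dividentity} by the compactly supported function of $v$ whose derivative is $\beta(v-t_1)-\beta(v-t_2)$. The result is
\begin{align}\label{Jmono}
J(t_1)\le J(t_2)+\tfrac14\int_{B(x_i,1)}|Ric|^2 .
\end{align}
For fixed $i$, the expansion of $f$ at its pole gives $J(t)\to8\pi^2$ as $t\to\infty$.

Suppose that at some scales $\lambda_i\to0$ the limit is a cone with vertex at the base point and volume ratio $\theta$. The rescaled Green functions converge to a harmonic function comparable to $d^{-2}$. By separation of variables it is a multiple of $d^{-2}$. The gradients converge strongly in $L^2$ and are bounded in $L^p$ by (P3). Hence $J(-2\log\lambda_i)\to8\pi^2\theta$.

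By a diagonal argument there are scales $r_i\ll r_i'\ll s_i'\ll s_i$ at which the limits are a tangent cone of $X'$ at infinity and a tangent cone of $X$ at $x$. Both assertions now follow from \eqref{Jmono}, the second by letting $t_2\to\infty$.
\end{proof}

\begin{proposition}\label{tame}
Every almost Ricci-flat sequence is tame.
\end{proposition}

\begin{proof}
Let $s(y)$ be the first radius at which $\theta(y,\cdot)=2$. Suppose $s(y_i)\le1/2$ at points a bounded distance from $x_i$. By point-picking we may assume that $s\ge s(y_i)/2$ on $B(y_i,A_is(y_i))$, where $A_i\to\infty$ slowly. Rescaled by $s(y_i)$, the sequence based at $y_i$ is tame. Its limit has $\theta(y,1)=2$, contrary to Lemma~\ref{mono}.
\end{proof}

By diagonal arguments, the class of limit spaces is closed under rescaling, change of base point and limits. Statements about almost Ricci-flat sequences also have equivalent quantitative forms, which we use freely. For instance, the bound $\theta\le2$ and (P1)--(P3) hold on all small balls inside $B(x,r)$ once the Ricci energy of a much larger ball, and $\mu r^2$, are small enough.

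\section{Local regularity}\label{regularity}

We say that $B(x,r)$ is \emph{$\delta$-regular} if
\[
\int_{B(x,r/\delta)}|Ric|^2+\mu r^2\delta^{-2}\le\delta
\]
and $\theta(y,s)\ge1-\delta$ for all $y\in B(x,r/\delta)$ and $s\le r/\delta$.

As $\delta\to0$, all rescalings of such a ball at smaller scales converge to spaces with $\theta\equiv1$. Every point of such a space is a vertex, so it is $\R^4$ with Lebesgue measure. In the other direction, Lemma~\ref{mono} and the monotonicity of $\theta$ on a limit space $X$ show:
\begin{equation}\label{getreg}
\begin{split}
&\text{if $y_i\to y\in X$ and $\theta(y)>1-\delta$, then for small fixed $r$}\\
&\text{the balls $B(y_i,r)$ are $\delta$-regular for all large $i$.}
\end{split}
\end{equation}

\subsection{Almost linear functions}

Write $n(y,s)=(\avg_{B(y,s)}|\nabla u|^2)^{1/2}$. A nonconstant harmonic function $u$ on $B(x,8r)$ is \emph{$\tau$-linear on $B(x,r)$} if
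\[
n(y,4r)\le2^\tau n(y,2r)\quad\text{for all }y\in B(x,r).
\]
In this section $\tau$ is small, $\delta$ is small depending on $\tau$, and $\psi$ denotes any quantity that tends to zero with $\tau$ and $\delta$. On a $\delta$-regular ball, harmonic approximations of the Euclidean coordinates are $\tau$-linear.

\begin{lemma}\label{linear}
Let $u$ be $\tau$-linear on a $\delta$-regular ball $B(x,r)$. Let $y\in B(x,r)$ and $s\le r$. Then
\[
n(y,s)\ge c(s/r)^\tau n(y,2r).
\]
In particular $\nabla u\ne0$ on $B(x,r)$. Moreover, with $n=n(y,s)$,
\[
\avg_{B(y,s)}\big(|\nabla u|-n\big)^2\le\psi n^2,\qquad\int_{B(y,s)}|\nabla^2u|^2\le\psi s^2n^2 .
\]
\end{lemma}

\begin{proof}
We claim that $n(y,2s)\le2^\tau n(y,s)$ implies $n(y,s)\le2^\tau n(y,s/2)$. If not, letting $\delta\to0$ gives a harmonic function on a Euclidean ball with $n(2)\le2^\tau$, $n(1)=1$ and $n(1/2)\le2^{-\tau}$. For such a function $n(t)^2=\sum_{k\ge0}c_kt^{2k}$ with $c_k\ge0$. Equality then holds in $n(1)^2\le n(2)n(1/2)$, so $n(t)=t^\tau$, which is impossible. Iterating the claim gives the first assertion.

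It follows that as $\tau,\delta\to0$, the normalized functions converge to linear functions on each ball $B(y,2s)$. This gives the second assertion. The third follows by integrating
\[
\tfrac12\Delta(|\nabla u|^2-n^2)=|\nabla^2u|^2+Ric(\nabla u,\nabla u)
\]
against a cutoff function, using (P2) and (P3).
\end{proof}

\subsection{Curvature estimates}

For a function $b$ without critical points, write $\nabla^2b=H+\lambda g$ with $H$ traceless, and put $Y=Y(b)=H/|\nabla b|$. We consider functions for which
\begin{align}\label{Zcond}
|\lambda|\le Z|\nabla b|,\qquad|\nabla\lambda|\le Z|H|
\end{align}
for some function $Z\ge0$. If $b$ is harmonic we take $Z=0$. If $b=1/f$ with $f>0$ harmonic, then $\lambda=|\nabla b|^2/2b$ and $\nabla\lambda=H(\nabla b)/b$, so we take $Z=|\nabla\log f|$.

\begin{lemma}\label{third}
There is $\epsilon_1>0$ with the following property. Let $\chi$ be a cutoff function supported in a $\delta$-regular ball. If \eqref{Zcond} holds and $\|Y\|_{L^4}+\|Z\|_{L^4}\le\epsilon_1$ on the support of $\chi$, then
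\[
\|\chi Y\|_{L^4}+\|\chi Rm\|_{L^2}\le C\|\chi Ric\|_{L^2}+C\big\||\nabla\chi|\,Y\big\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Put $\zeta=\chi/|\nabla b|$ and
\begin{gather*}
e=\|\chi Rm\|_{L^2},\qquad\varrho=\|\chi Ric\|_{L^2},\qquad a=\|\zeta\nabla H\|_{L^2},\\
q=\big\|(|\nabla\chi|+\chi|Y|+\chi Z)\,Y\big\|_{L^2}.
\end{gather*}
Note that $\||\nabla\zeta|H\|_{L^2}+\|\zeta\nabla\lambda\|_{L^2}\le Cq$. The Ricci identity gives
\begin{align}\label{curl}
\begin{split}
\nabla_kH_{ij}-\nabla_iH_{kj}&=\pm R_{kijl}\nabla_lb-g_{ij}\nabla_k\lambda+g_{kj}\nabla_i\lambda,\\
\dv H&=Ric(\nabla b)+3\nabla\lambda .
\end{split}
\end{align}
Integration by parts expresses $a^2$ through the left sides of \eqref{curl}, with errors bounded by $C\int\chi^2|Rm||Y|^2\le Ceq$ and by $Caq$. Hence $a\le C(e+q)$.

In dimension four, $W_{kijl}W_{kijm}=\frac14|W|^2g_{lm}$. Pair the first line of \eqref{curl} with $\zeta^2W_{kijl}\nabla_lb$. Since $W$ is traceless, the terms containing $\lambda$ drop out, and
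\[
\int\chi^2|W|^2\le Ce\varrho+C\Big|\int\zeta^2W_{kijl}\nabla_lb\,\nabla_kH_{ij}\Big| .
\]
Integrate the last term by parts. When $\nabla_k$ falls on $\zeta^2$ or on $\nabla_lb$, we get terms bounded by $Ceq$. When it falls on $W$, the Bianchi identity replaces $\nabla_kW_{kijl}$ by first derivatives of $Ric$. A second integration by parts bounds this term by $C\varrho(a+q)$. Thus
\[
e^2\le C\big(\varrho^2+e\varrho+eq+\varrho(a+q)\big),
\]
and so $e+a\le C(\varrho+q)$.

The Sobolev inequality gives $\|\chi Y\|_{L^4}\le C(a+q)$. Finally,
\[
q\le\big\||\nabla\chi|Y\big\|_{L^2}+\epsilon_1\|\chi Y\|_{L^4},
\]
and the last term is absorbed.
\end{proof}

\begin{proposition}\label{epsreg}
Let $u$ be $\tau$-linear on a $\delta$-regular ball $B(x,r)$. Then
\begin{align}\label{smallY}
\|Y(u)\|_{L^4(B(x,r/2))}+\|Rm\|_{L^2(B(x,r/2))}\le\psi .
\end{align}
Consider next a sequence of such balls and functions, with $r=1$ and Ricci energy tending to zero. Let $b=u$, or let $b=1/u$ with $u>0$ and $\|\nabla\log u\|_{L^4}$ small. If $Y(b)\to0$ in measure, then $\int_{B(x,1/4)}|Rm|^2\to0$.
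\end{proposition}

\begin{proof}
Suppose first that $B(y,2t)\subset B(x,r)$ and $\|Y\|_{L^4(B(y,2t))}\le\epsilon_1$. By Lemma~\ref{linear}, $|\nabla u|\ge n(y,2t)/2$ outside a fraction $\psi$ of this ball. Use the Hessian bound of that lemma on the good part, and H\"older's inequality on the rest. This gives $t^{-1}\|Y\|_{L^2(B(y,2t))}\le\psi$. By Lemma~\ref{third}, the estimate \eqref{smallY} holds on $B(y,t)$.

Fix $\epsilon_2\ll\epsilon_1$ and put $\ell(y)=(r-d(x,y))/100$. Let $t(y)\le\ell(y)$ be the largest radius with $\|Y\|_{L^4(B(y,t(y)))}\le\epsilon_2$. Suppose that $t/\ell$ has a minimum less than $1$, at a point $y$. Then $t\ge t(y)/2$ on $B(y,2t(y))$, so a covering argument gives
\[
\|Y\|_{L^4(B(y,2t(y)))}\le C\epsilon_2\le\epsilon_1 .
\]
The first paragraph then gives $\epsilon_2\le\psi$, a contradiction. Hence $t=\ell$, and \eqref{smallY} follows by covering $B(x,r/2)$.

For the last statement, $|Y(b)|\le|Y(u)|+2Z$. So $Y(b)$ is small in $L^4$ and tends to zero in $L^2$, and Lemma~\ref{third} applies.
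\end{proof}

\begin{lemma}\label{negative}
Let $u_1,\dots,u_k$ be $\tau$-linear on a $\delta$-regular ball $B(x,1)$, with $n(x,8)\le C$. Let $\mathcal A\subset\R^k$ be a bounded set such that, for every $a\in\mathcal A$, the function $u_a=\sum a_ju_j$ is $\tau$-linear and has $n(x,1)\ge c$. Then $\sup_{a\in\mathcal A}|\nabla u_a|^{-1}$ is bounded in $L^p(B(x,1/4))$ for every $p<1/\tau$.
\end{lemma}

\begin{proof}
The function $K=(\sum|\nabla^2u_j|)(\sum|\nabla u_j|)$ is bounded in $L^2(B(x,1/2))$, by \eqref{smallY} and (P3). Let $\Lambda$ be $1$ plus the maximal function of $K^2$ on this ball. By (P1) and telescoping,
\[
\big||\nabla u_a|^2(y)-\avg_{B(y,s)}|\nabla u_a|^2\big|\le Cs\Lambda(y)^{1/2}.
\]
The average is at least $cs^{2\tau}$ by Lemma~\ref{linear}. Taking $s$ to be a small multiple of $\Lambda(y)^{-1}$ gives $|\nabla u_a|(y)\ge c\Lambda(y)^{-\tau}$ for all $a\in\mathcal A$. Since $\Lambda$ is bounded in weak $L^1$, the lemma follows.
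\end{proof}

\subsection{Flat limits and necks}

\begin{proposition}\label{flat}
Let $B(x_i,1)$ be $\delta$-regular, with $\mu_i\to0$ and $\int_{B(x_i,1)}|Rm|^2\to0$. Then the balls $B(x_i,c)$ converge to a Euclidean ball with Lebesgue measure. The orientations of the $M_i$ induce compatible orientations on overlapping limit balls.
\end{proposition}

\begin{proof}
Let $u=(u_1,\dots,u_4)$ be harmonic approximations of the Euclidean coordinates. Every nonzero linear combination of the $u_j$ is $\tau$-linear, so $du$ is invertible. By the proof of Lemma~\ref{linear}, on every smaller ball some linear transform of $u$ is close to an isometry at the scale of that ball. So $u$ is injective. It is therefore a chart on a ball of fixed size, and its image contains a fixed Euclidean ball $D$.

By (P3) and Lemma~\ref{negative}, the coefficients of $g$ and $g^{-1}$ in this chart are bounded in $L^p(D)$, where $p$ is as large as we wish. Consequently the curvature form $\Omega$, measured with the Euclidean metric in its form indices, tends to zero in $L^{3/2}(D)$.

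For $z\in D$, take an oriented orthonormal coframe $e^a$ that is parallel along the Euclidean rays from $z$. Its connection form satisfies
\[
|A|(y)\le C\int_0^1|\Omega|(z+t(y-z))\,dt .
\]
Averaging over $z$, we can choose $z$ so that $A\to0$ in $L^{3/2}(D)$. Then $\nabla e^a$ and $de^a$ tend to zero in $L^{5/4}$, while $e^a$ is bounded in $L^p$. The homotopy operator of \cite{IL} and interpolation give functions $w^a$ with $dw^a-e^a\to0$ in $L^8$. The maps $w=(w^1,\dots,w^4)$ are equicontinuous.

Apply the segment inequality of \cite{CC} to the weighted metric of Lemma~\ref{gauge}. For most pairs of points near $x_i$, the integrals of $|\nabla e^a|$, $|dw^a-e^a|$, $|\nabla f|$ and $|e^f-1|$ along the minimizing $\bar g$-geodesic tend to zero. Along such a geodesic the unit tangent has almost constant components in the coframe. Hence $|w(y)-w(y')|-d(y,y')\to0$.

The limit of $w$ is therefore an isometric embedding. It is open, by invariance of domain in the chart $u$. Since $dw^1\wedge\dots\wedge dw^4-dV\to0$ in $L^1$, it carries the limit measure to Lebesgue measure. Two such charts come from oriented frames, so they induce the same orientation.
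\end{proof}

Let $\rho>0$ be a $1$-Lipschitz function and let $\kappa>0$ be small. We say that $\rho$ is \emph{almost linear at $x$}, at relative scale $\kappa$, if the ball of radius $r=\kappa\rho(x)$ about $x$ is $\delta$-regular and there is a harmonic function $u$ on $B(x,20r)$ with
\[
|u-\rho|\le\delta r,\qquad\avg(|\nabla u|-1)^2\le\delta .
\]

\begin{lemma}\label{neck}
Let $0\le\Phi\le1$ be compactly supported, with $\rho|\nabla\Phi|\le C$. Suppose that $\rho$ is almost linear at every point of the support of $\Phi$, and that the support of $\nabla\Phi$ is covered by $k$ of the balls $B(x,\kappa\rho(x)/100)$. Then
\[
\int\Phi|Rm|^2\le C\int\Phi|Ric|^2+Ck .
\]
\end{lemma}

\begin{proof}
Cover the support of $\Phi$ by balls $B(x_j,\kappa\rho(x_j)/10)$ with bounded overlap. Let $u_j$ be the corresponding harmonic functions, and let $\phi_j$ be a subordinate partition of unity with $\kappa\rho|\nabla\phi_j|\le C$.

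On overlaps the $u_j$ are close in $C^0$, hence in $H^1$. So their convex combinations with constant coefficients are $\tau$-linear. At each point, the vector field $\xi=\sum\phi_j\nabla u_j$ agrees with the gradient of such a combination. By Lemma~\ref{linear} it has no zeros.

Put $\nu=\xi/|\xi|$. By \eqref{smallY}, (P3) and Lemma~\ref{negative}, $\nabla\nu$ is bounded in $L^3$ on each ball rescaled to unit size. Chern's formula writes the integrand of \eqref{GB} as $d\Pi$, with
\[
|\Pi|\le C\big(|Rm||\nabla\nu|+|\nabla\nu|^3\big).
\]
By \eqref{smallY}, $|\int d\Phi\wedge\Pi|\le Ck$, which proves the lemma.
\end{proof}

From now on $\tau$ and $\delta$ are fixed, so small that all the results of this section hold.

\section{Limits that split off a line}\label{edges}

\begin{theorem}\label{split}
A limit space which splits off a line is $\R^4$ with Lebesgue measure.
\end{theorem}

We call such a limit space \emph{split}, and call a point $y$ \emph{singular} if $\theta(y)<1$.

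\subsection{The least singular example}

Let $X$ be split, and suppose $\theta(y)>1-\delta$. Approximate the splitting function by harmonic functions $u_i$. Their Hessians tend to zero in $L^2$, as in Lemma~\ref{linear}. By \eqref{getreg} and Propositions \ref{epsreg} and \ref{flat}, a neighborhood of $y$ is Euclidean.

Thus every singular point of $X$ has $\theta\le1-\delta$, and the remaining points form an oriented flat manifold. By the lower volume bound and the injectivity radius estimate of \cite{CGT},
\begin{align}\label{offspine}
\theta(y,cd)=1\quad\text{if $y$ has distance at least $d$ from the singular set.}
\end{align}
If there are no singular points, then $X=\R^4$.

Suppose that the theorem is false. Let $\theta_*\le1-\delta$ be the supremum of $\theta(y)$ over all singular points $y$ of all split limit spaces. Taking tangent cones and then a limit, we obtain a split cone $X_*$ with $\theta(X_*)=\theta_*$.

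If $X'$ is split and $\theta(X')\ge\theta_*$, then each singular point $y\in X'$ satisfies $\theta_*\ge\theta(y)\ge\theta(X')\ge\theta_*$, and so is a vertex. Hence:
\begin{equation}\label{dichotomy}
\begin{split}
&\text{either $X'$ has no singular points, or $X'=\R^k\times C(L)$ with $k\ge1$,}\\
&\text{and its singular set is the spine $\Sigma=\R^k\times\{o\}$, on which $\theta\equiv\theta_*$.}
\end{split}
\end{equation}

Apply this to $X_*$. If $k=1$, then $L$ is a closed, connected, oriented surface of curvature $1$. So $L=S^2$ and $\theta_*=1$, which is false. Therefore $k\ge2$.

Let $(M_i,x_i)$ converge to $X_*$, with $x_i$ converging to a vertex. Let $u=u_i:B(x_i,10)\to\R^2$ be harmonic maps converging to two of the coordinates of $\R^k$. Then
\begin{align}\label{hess0}
\int_{B(x_i,5)}|\nabla^2u|^2\to0 .
\end{align}
We will show that the balls on which the splitting breaks down have images of small total area under $u$, and yet these images essentially cover a fixed disk.

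\subsection{The stopping balls}

Let $\alpha>0$ be small. For $y\in B(x_i,1)$, let $s(y)$ be the supremum of the radii $t\le1$ with
\[
\int_{B(y,t)}|\nabla^2u|^2\ge\alpha^2t^2n(y,t)^2,
\]
and put $s(y)=0$ if there are none. By \eqref{hess0}, $\sup s\to0$. For $s(y)\le t\le1$, (P1) applied to $|\nabla u|$ gives
\begin{align}\label{slow}
n(y,t/2)=(1+O(\alpha))\,n(y,t).
\end{align}
Together with (P3), this shows that when $s=s(y)>0$,
\[
\big(\osc_{B(y,3s)}u\big)^2\le Cs^2n(y,s)^2\le C\alpha^{-2}\int_{B(y,s)}|\nabla^2u|^2 .
\]
Given finitely many balls $B(y,s(y))$, choose a disjoint subfamily such that each ball lies in the triple of a chosen one. We conclude that
\begin{align}\label{area}
\text{area}\Big(\bigcup\text{convex hull of }u\big(B(y,s(y))\big)\Big)\le C\alpha^{-2}\int_{B(x_i,5)}|\nabla^2u|^2 ,
\end{align}
and the right side tends to zero.

Let $\eta>0$ be small. Call $y$ \emph{$r$-pinched} if $\theta(y,\eta r)\le\theta_*+\eta$, and \emph{$r$-active} if $s(y)<20r$.

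\begin{lemma}\label{spine}
Given a small $\eta$, there is $\alpha>0$ such that the following holds for large $i$. Let $r\le1/100$, and let $y\in B(x_i,1)$ be $r$-pinched and $r$-active. Then $B(y,100r)$ is $\eta r$-close to a ball in a singular space as in \eqref{dichotomy}. Moreover, within $B(y,10r)$,
\begin{itemize}
\item[(a)] all $r$-pinched and all $\frac34r$-pinched points lie within $C\eta r$ of $\Sigma$;
\item[(b)] every point of $\Sigma$ lies within $\eta r$ of a $\frac34r$-pinched point.
\end{itemize}
\end{lemma}

\begin{proof}
Otherwise take counterexamples $(y,r)$ with $\alpha\to0$ and $i\to\infty$, and rescale by $r$. If $r$ does not tend to zero, the limit $X'$ is a rescaling of $X_*$. If $r\to0$, then $\theta(X')\ge\theta_*$ by Lemma~\ref{mono}. In that case, by \eqref{slow} and (P1), a normalized component of $u$ converges to a harmonic function on $X'$ whose gradient has constant nonzero length. So $X'$ is split in both cases.

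The limit of $y$ has $\theta(y,\eta)<1$, so $X'$ is singular. Now (a) follows from \eqref{offspine}, and (b) from the fact that $\theta\equiv\theta_*$ on $\Sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{split}}

Put $r_j=(3/4)^j/100$. An \emph{edge} or \emph{triangle of level $j$} is a pair or triple of $r_j$-pinched points with mutual distances at most $r_j$. Using Lemma~\ref{spine}, make the following choices once and for all.
\begin{itemize}
\item For each $r_j$-pinched, $r_j$-active point $y$, choose an $r_{j+1}$-pinched point $y'$ with $d(y,y')\le C\eta r_j$.
\item For each edge $\{y,z\}$ of level $j$ with both ends $r_j$-active, choose an $r_{j+1}$-pinched point $m$ whose distances to $y$ and $z$ are at most $\frac12d(y,z)+C\eta r_j$.
\end{itemize}
The spine is Euclidean, so $m$ lies within $C\sqrt\eta\,r_j$ of the midpoint of the projections of $y$ and $z$ to it. Fix $\eta$ so small that $C\sqrt\eta\ll1$. A triangle of level $j$ with three active vertices then yields four triangles of level $j+1$, by subdivision at the midpoints.

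Fix a large $i$. Since $M_i$ is smooth, there are no $r_j$-pinched points in $B(x_i,1)$ for large $j$. We may therefore attach a curve to each edge $\{y,z\}$ of level $j$ by downward induction on $j$. If one end is not $r_j$-active, the curve is a minimizing geodesic. Otherwise it consists of a chosen geodesic from $y$ to $y'$, the curves of $\{y',m\}$ and $\{m,z'\}$, and the chosen geodesic from $z'$ to $z$.

The curve of an edge of level $j$ stays within $8r_j$ of its ends. The three curves of a triangle form a loop. If the triangle can be subdivided, its loop is the sum modulo $2$ of the loops of the four smaller triangles, because the short geodesics and the interior curves each occur twice.

Start with a triangle of level $0$ approximating an equilateral triangle of side $r_0/2$ in the plane $\R^2\subset\Sigma\subset X_*$. For large $i$, all vertices are active up to any prescribed level. So the image under $u$ of its loop follows the sides of the planar triangle to within $C\sqrt\eta\,r_0$. It therefore winds once around every point of a fixed disk $D$.

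Almost every $z\in D$ avoids the images of the finitely many curves that occur. For such a $z$, we pass repeatedly to a smaller triangle whose loop has odd winding number about $z$. The process ends at a triangle of some level $j$ with a vertex $y$ that is not $r_j$-active. Its loop lies in $B(y,20r_j)\subset B(y,s(y))$. Hence $z$ lies in the convex hull of $u(B(y,s(y)))$. This contradicts \eqref{area}. \qed

\section{The local energy bound}\label{energy}

By Theorem~\ref{split}, if a limit space is a cone, then $\theta(y)=1$ at every point other than the vertex. We need a uniform version of this.

\begin{lemma}\label{conical}
There are $\eta,\kappa>0$ with the following property. Let $(X,x)$ be the limit of $(M_i,x_i)$, and suppose $\theta(x)-\theta(X)\le2\eta$. Then for large $i$, the function $\rho=d(x_i,\cdot)$ is almost linear at relative scale $\kappa$ at every point of $\{1/2\le\rho\le2\}$.
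\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\kappa\to0$ and with $\eta\to0$ much faster, and rescale by $\kappa\rho$ at a point where the conclusion fails. The spaces $X$ approach cones. So the rescaled limit splits off a line, and $\rho$, suitably normalized, converges to the coordinate on that line. By Theorem~\ref{split} the limit is $\R^4$. Lemma~\ref{mono} gives $\delta$-regularity, and a harmonic approximation of the coordinate gives the function $u$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Say that a pointed limit space $(X,x)$ \emph{blows up} if it is the limit of an almost Ricci-flat sequence with $\int_{B(x_i,r)}|Rm|^2\to\infty$ for every $r>0$. If the theorem is false, there is an almost Ricci-flat sequence whose unit balls have unbounded energy. So some $(X,x)$ blows up.

Let $\theta_0$ be the supremum of $\theta(x)$ over all such spaces. By \eqref{getreg} and \eqref{smallY}, $\theta_0\le1-\delta$. Take $\eta<\delta$ as in Lemma~\ref{conical}, and choose $(X,x)$ which blows up and has $\theta(x)>\theta_0-\eta$. By a diagonal argument, we may assume that $X$ is a cone with vertex $x$.

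Let $r_i>0$ be the smallest radius such that $\theta(y_i,r_i)\le\theta_0+\eta$ for some $y_i$ in the closed ball $\bar B(x_i,1)$. Since $\theta(x)\le\theta_0$, we have $r_i\to0$. Since $\theta=1$ away from the vertex, Lemma~\ref{mono} shows that $y_i\to x$.

By the same lemma, any limit based at $y_i$, at scales $r_i\ll s_i\ll1$, has volume ratios at its base point between $\theta_0-\eta$ and $\theta_0+\eta$. Lemma~\ref{conical} therefore gives a constant $K$ such that, for large $i$, the function $\rho=d(y_i,\cdot)$ is almost linear on $\{Kr_i\le\rho\le1/K\}$. By Lemma~\ref{neck}, the energy of $\{2Kr_i\le\rho\le1/(2K)\}$ is bounded independently of $i$.

The energy of $B(y_i,1/(2K))$ tends to infinity. So the energy of $B(y_i,2Kr_i)$ does too. Hence the limit at scale $r_i$ blows up at some point $y$. But $\theta(y)\ge\theta_0+\eta$ by the minimality of $r_i$. This contradicts the definition of $\theta_0$.
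\end{proof}

\section{Volume growth and the global estimate}\label{growth}

We now prove Theorem~\ref{main}. We may assume $\mathcal E<\infty$. Decrease $\epsilon_0$ so that, under the hypotheses of Theorem~\ref{local}, the bound $\theta\le2$ and (P1)--(P3) also hold on all balls in $B(x,\epsilon_0r)$. If $\mu=0$ and $\int_M|Ric|^2\le\epsilon_0$, the theorem follows by letting $r\to\infty$, so we exclude this case.

\subsection{The scale function}

Let $r(x)$ be the largest radius for which the hypotheses of Theorem~\ref{local} hold at $x$. It is a positive $1$-Lipschitz function, and it is proper if $M$ is noncompact.

Choose points $p_1,p_2,\dots$ successively, and put $r_j=r(p_j)$. The point $p_j$ minimizes $r$ among the points $x$ with $d(x,p_l)\ge r(x)+r_l$ for all $l<j$. The balls $B(p_j,r_j)$ are disjoint. Each has Ricci energy $\epsilon_0$ or volume at least $c\mu^{-2}$. So there are at most $C\mathcal E$ of these points, which we call \emph{centers}.

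Define
\[
\rho(x)=\min_j\big(r_j+d(x,p_j)\big),\qquad g_*=\rho^{-2}g,
\]
and write $B_*$ for the balls of $g_*$. For each $x$ there is a $j$ with $r_j\le r(x)$ and $d(x,p_j)\le2r(x)$. Hence $\rho\le3r$. It follows that the balls $B_*(x,c)$ have bounded energy and have $g_*$-volume comparable to $1$.

We have $|\nabla\rho|=1$ almost everywhere. Along a minimizing geodesic from $x$ to a center realizing $\rho(x)$, the function $\rho$ decreases at unit speed.

Fix a maximal net $\{x_a\}$ for $g_*$, of small fixed mesh, and a subordinate partition of unity $\phi_a$ with bounded $g_*$-Lipschitz constants. A ball $B_*(x,R)$ contains at most $C(R)$ net points.

Call $x$ \emph{$\epsilon$-exceptional} if $\mu\rho(x)^2>\epsilon$, or if $B_*(x,1/\epsilon)$ contains a center or has Ricci energy greater than $\epsilon$. The number of $\epsilon$-exceptional net points is at most $C(\epsilon)\mathcal E$.

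For a compactly supported Lipschitz function $\phi$, set
\[
D(\phi)=\int\langle\nabla\phi,\nabla\rho\rangle\,\rho^{-3}dV=\tfrac12\int\phi\,\Delta\rho^{-2}.
\]
This quantity is scale-invariant.

\begin{lemma}\label{defect}
Let $x_i\in M_i$ be points that are not $\epsilon_i$-exceptional, where $\epsilon_i\to0$.
\begin{itemize}
\item[(a)] If $\phi_i\ge0$ is supported in $B_*(x_i,R)$, with $R$ fixed, and has bounded $g_*$-Lipschitz constant, then $\liminf D(\phi_i)\ge0$.
\item[(b)] Suppose that $\limsup D(\phi_a)\le0$ for all net points at bounded $g_*$-distance from $x_i$. Then $(M_i,g_*,\rho^{-4}dV,x_i)$ converges to a round cylinder $\R\times S^3/\Gamma$, and $\log(\rho/\rho(x_i))$ converges to the first coordinate. Moreover, for large $i$, the function $\rho$ is almost linear on each $B_*(x_i,R)$, at a relative scale depending only on $C_S$.
\end{itemize}
\end{lemma}

\begin{proof}
Rescale so that $\rho(x_i)=1$. Fix a small $t>0$. Apply Lemma~\ref{gauge} on $U=B_*(x_i,R')$, where $R'$ is large depending on $R$ and $t$. Let $\bar\rho$ be $t$ plus the $\bar g$-distance to $\{\rho\le t\}$. Then $\bar\rho\ge\rho$. Applying part (iii) of that lemma to geodesics running toward a center gives $\bar\rho-\rho\to0$ on $B_*(x_i,R+1)$. The relevant minimizing $\bar g$-geodesics have $g_*$-length at most $C(R)/t$, so they stay well inside $U$.

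By weighted Laplacian comparison, $h=(\bar\rho-t)^{2-N}$ is subharmonic on $B_*(x_i,R+1)$, and $\Delta\bar\rho$ has locally bounded mass there. So for a cutoff function $\zeta$, integration by parts gives $\int\zeta\langle\nabla(\bar\rho-\rho),\nabla\bar\rho\rangle\to0$. Since $|\nabla\bar\rho|=e^f$ and $|\nabla\rho|=1$, it follows that $\nabla\bar\rho-\nabla\rho\to0$ in $L^2$. Letting $t\to0$ slowly, we get subharmonic functions $h$ with $h-\rho^{-2}\to0$, locally uniformly and in $H^1$. This proves (a).

In case (b), the local mass of $\Delta h$ tends to zero. Let $u$ be the harmonic replacement of $h$ on a small ball $B_*(y,c)$. Then $\int|\nabla(u-h)|^2=\int(u-h)\Delta h\to0$. Put $v=\log u$. It follows, using (P3), that $|\nabla v|^2-4u\to0$ locally in $L^2$. As $u$ is harmonic, \eqref{boch} gives, for a cutoff function as in (P2),
\[
\int\chi|T|^2=\tfrac12\int\big(|\nabla v|^2-4u\big)\Delta\chi-\int\chi\,Ric(\nabla v,\nabla v)\longrightarrow0 .
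\]

Now rescale near $y$ by factors tending to zero slowly. The function $u$, suitably normalized, converges to a harmonic function with gradient of length $1$. So the limit is $\R^4$ by Theorem~\ref{split}. As in Lemma~\ref{conical}, $\rho$ is therefore almost linear at a fixed relative scale. At that scale $u$ is $\tau$-linear, and $\|\nabla v\|_{L^4}$ is small. Since $|Y(1/u)|=|T|/|\nabla v|$, Propositions \ref{epsreg} and \ref{flat} show that the limit is flat.

On the flat limit, $\rho^{-2}$ is harmonic and $|\nabla\rho|=1$. By \eqref{boch}, $\nabla^2\rho^2=2g$. The limit is complete for $\rho^{-2}g$, so the level sets of $\rho$ are complete and have curvature $\rho^{-2}$. The gradient flow of $\rho$ identifies the limit with the punctured cone over $S^3/\Gamma$.
\end{proof}

The order of $\Gamma$ is bounded by the lower volume estimate. Fix $\sigma>0$, much smaller than the gaps between the possible values of $2\pi^2/|\Gamma|$. Call $x$ a \emph{neck point} if $\rho$ is almost linear on $B_*(x,100)$, and this ball, with its measure and the function $\log(\rho/\rho(x))$, is $\sigma$-close to the corresponding ball in one of the cylinders above.

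By Lemma~\ref{defect}(b), there are $\eta,L>0$ such that for all small $\epsilon$:
\begin{equation}\label{nonneck}
\begin{split}
&\text{if $x$ is neither $\epsilon$-exceptional nor a neck point,}\\
&\text{then $D(\phi_a)>\eta$ for some $x_a\in B_*(x,L)$.}
\end{split}
\end{equation}

\subsection{Tubes}

Let $x$ be a neck point, and let $j$ be an integer with $|\log\rho(x)-j|\le2$. We call
\[
B_*(x,20)\cap\{j\le\log\rho\le j+1\}
\]
a \emph{cell}. It is a full cross-section of the approximate cylinder. Two cells with the same $j$ either coincide or are far apart. So a cell adjoins at most one cell above it and one below it.

A \emph{tube} is a finite string of consecutive cells. On a tube, let $F(s)$ be the $g_*$-volume of the part where $s<\log\rho<s+1$. The function $F$ is continuous, and it stays close to a single value $F_0=2\pi^2/|\Gamma|$. Let $\Phi$ be the function of $\log\rho$ on the tube which rises linearly from $0$ to $1$ on $[s,s+1]$ and falls linearly to $0$ on $[s',s'+1]$, extended by zero. Then
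\begin{align}\label{tubeD}
D(\Phi)=F(s)-F(s').
\end{align}

\begin{lemma}\label{drift}
Given $\eta'>0$, there is $\epsilon>0$ such that $F(s')\le F(s)+\eta'$ whenever $s\le s'$, on every tube near which there are no $\epsilon$-exceptional net points.
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $\epsilon\to0$. Choose a value $F_1\in[F(s)+\eta'/4,F(s')]$ with $|F_1-F_0|\ge\eta'/4$. Let $s_1>s$ be the first parameter at which $F=F_1$.

By Lemma~\ref{defect}(a) and \eqref{tubeD}, $F$ is asymptotically nonincreasing on intervals of bounded length. Hence $s_1-s\to\infty$, and $F(s_1-t)\to F_1$ for each fixed $t\ge0$. So $D(\Phi)\to0$ for all the functions $\Phi$ above that are supported below $s_1$, at bounded distance from it. Applying Lemma~\ref{defect}(a) to $\Phi-\phi_a$, we get $\limsup D(\phi_a)\le0$ in that region.

Lemma~\ref{defect}(b) now applies at base points moving slowly down the tube. It shows that the limit of $F_1$ has the form $2\pi^2/|\Gamma'|$. This value is close to $F_0$ but different from it, contrary to the choice of $\sigma$.
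\end{proof}

\subsection{Completion of the proof}

We will choose $\eta'\ll\eta$ below, and then $\epsilon$ so that Lemma~\ref{drift} holds and Lemma~\ref{defect}(a) holds with error $\eta'$. Constants denoted $C_L$ may depend on $L$ and $\eta$, but not on $\eta'$ or $\epsilon$. Let $\mathfrak e\le C(\epsilon)\mathcal E$ be the number of $\epsilon$-exceptional net points.

Fix a large integer $k$. Let $\chi$ be the function of $\log\rho$ that equals $1$ up to $k$, vanishes beyond $k+1$, and is linear in between. Then
\[
D(\chi)=-F_*,\qquad F_*=\int_{k<\log\rho<k+1}\rho^{-4}dV .
\]
If $M$ is closed, we take $k$ so large that $\chi\equiv1$.

Among the net points with $\log\rho\le k+2$, \emph{mark} those which are $\epsilon$-exceptional, or are not neck points, or have $\log\rho>k+\frac12$. Let $\mathfrak m$ be the number of marked points.

Consider the cells in $\{\log\rho\le k\}$ at $g_*$-distance greater than $L+2$ from every marked point. Group them into maximal tubes. Each tube ends within distance $L+30$ of a marked point, so there are at most $C_L\mathfrak m$ tubes. On each tube with at least two cells, let $\Phi$ rise from $0$ to $1$ on the first cell and fall to $0$ on the last. Put $\Phi=0$ elsewhere.

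Then $0\le\Phi\le\chi$, and $\chi-\Phi$ is supported within distance $L+30$ of the marked points. By \eqref{tubeD} and Lemma~\ref{drift},
\[
D(\Phi)\ge-C_L\eta'\mathfrak m .
\]

Put $D_a=D((\chi-\Phi)\phi_a)$, so that $\sum D_a=-F_*-D(\Phi)$. At most $C_L\mathfrak m$ of the $D_a$ are nonzero. Each is at least $-C$, and is at least $-\eta'$ unless $x_a$ is exceptional. Therefore
\begin{align}\label{upper}
F_*+\sum_a(D_a)_+\le C\mathfrak e+C_L\eta'\mathfrak m .
\end{align}

On the other hand, by \eqref{nonneck}, each marked point lies within distance $L+2$ of one of the following:
\begin{itemize}
\item an exceptional net point;
\item a point with $\log\rho=k+\frac12$;
\item a nonexceptional net point $x_a$ with $D(\phi_a)>\eta$, such that $\chi\ge\frac12$ and $\Phi=0$ on the support of $\phi_a$.
\end{itemize}
A small ball about a point of the second kind contributes at least $c$ to $F_*$. At a point of the third kind, Lemma~\ref{defect}(a) applied to $(\chi-\frac12)\phi_a$ gives $D_a\ge\eta/2-\eta'\ge\eta/4$. Hence
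\begin{align}\label{lower}
\mathfrak m\le C_L\Big(\mathfrak e+F_*+\sum_a(D_a)_+\Big).
\end{align}
Choose $\eta'$ small in terms of $C_L$. Then \eqref{upper} and \eqref{lower} give $\mathfrak m\le C\mathcal E$, uniformly in $k$.

The supports of $\chi-\Phi$ and of $\nabla\Phi$ are covered by $C\mathfrak m$ small $g_*$-balls. Each of these has bounded energy by Theorem~\ref{local}. With Lemma~\ref{neck}, we obtain
\[
\int\chi|Rm|^2\le C\int_M|Ric|^2+C\mathfrak m\le C\mathcal E .
\]
Letting $k\to\infty$ proves the curvature estimate.

Finally, every net point with $\log\rho\le k$ is either near a marked point or near one of the $C\mathcal E$ tubes. So each set $\{j\le\log\rho\le j+1\}$ contains at most $C\mathcal E$ net points. Summing over $j$ gives $Vol\{\rho\le t\}\le C\mathcal E t^4$. A ball $B(x,r)$ with $r\ge c\rho(x)$ is contained in $\{\rho\le Cr\}$, and smaller balls have $\theta\le2$. This completes the proof of Theorem~\ref{main}. \qed

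\section{Critical metrics and conformal invariants}\label{applications}

\begin{proof}[Proof of Corollary \ref{ale}]
Theorem~\ref{main} gives $\int_M|Rm|^2<\infty$. By \cite[Theorem 1.1]{TV1}, whose hypothesis on the first Betti number was removed in \cite{TV3}, a complete scalar-flat Bach-flat $4$-manifold with finite energy and finite Sobolev constant has finitely many ends, each ALE of order $0$. By \cite{AV}, such an end is ALE of order $2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conf}]
The quantities $\mathcal Y$, $\sigma$ and $\int|W|^2$ are conformally invariant. We may thus take $g$ to be a Yamabe minimizer of unit volume. Then \eqref{sob} holds with $\mu=1$ and $C_S=\max\{1,6/\mathcal Y_0\}$, and
\[
\int_M|Ric|^2=\tfrac13\mathcal Y^2-2\sigma .
\]
Since $\mathcal Y\le\mathcal Y(S^4)$, the first assertion follows from Theorem~\ref{main}. The second follows from the first, because $\mathcal Y^2\ge24\sigma$.

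Under the hypotheses of the second assertion, \eqref{GB} bounds $\chi(M)$. There are finitely many unimodular forms of each rank, so Freedman's theorem \cite{Fr} gives the statement on homeomorphism types. Finally, \cite{CQY} shows that the closed Bach-flat $4$-manifolds with $\mathcal Y>0$, $\sigma\ge\sigma_0$ and $\int|W|^2\le\Lambda$ have finitely many diffeomorphism types. We have just shown that the last condition follows from the other two.
\end{proof}

\end{document}
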